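# Exact two-time asymptotics for flat KPZ growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferrari and Spohn conjectured that, for KPZ growth from a flat interface, the covariance of the heights at times $\tau\ll1$ and $1$ has order $\tau^{4/3}$. The upper bound has been known only up to diverging factors. We prove the conjecture and find the exact leading term. It is a universal constant times $\tau^{4/3}$ times the polymer endpoint density. The result holds for the KPZ fixed point, and for the inverse-gamma polymer at all times $1\le r\ll n$, including fixed $r$. It extends to nonlinear functions of the two heights. We also prove a local limit theorem for the polymer endpoint.

## 1. Introduction

### 1.1 The problem and previous results

Fix $\mu>0$. Let $(Y_v)_{v\in\mathbb Z^2}$ be i.i.d. with density $\Gamma(\mu)^{-1}y^{-\mu-1}e^{-1/y}$. The weight of an up-right path is the product of $Y_v$ over its vertices other than the last. Write $[t,x]=(t+x,t-x)$, and call $t$ the time and $x$ the position. Let $Z(s,x;t,y)$ be the total weight of the paths from $[s,x]$ to $[t,y]$. The free energy with flat initial condition and its rescaling are
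$$h_t(y)=\log\sum_{x\in\mathbb Z}Z(0,x;t,y),\qquad H_t(y)=\frac{h_t(y)-\Lambda t}{\alpha t^{1/3}}.$$
In terms of the polygamma functions, the scaling constants are
$$\Lambda=-2\Psi_0(\mu/2),\qquad \alpha=|\Psi_2(\mu/2)|^{1/3},\qquad \beta=\alpha^2/\Psi_1(\mu/2).$$
On the spatial scale $\beta t^{2/3}$, the scaling limit is the flat KPZ fixed point $\mathfrak h_t(y)=\sup_x\mathcal L(x,0;y,t)$, where $\mathcal L$ is the directed landscape [14].

Following physics predictions and experiments [19, 25], Ferrari and Spohn [17] studied two-time covariances for droplet, stationary and flat initial data. For droplet and stationary data the sharp order is known [2, 4, 5, 16]. For flat data they conjectured that $\operatorname{Cov}(\mathfrak h_\tau(0),\mathfrak h_1(0))\asymp\tau^{4/3}$. The best previous results are the following.

- Basu, Ganguly and Zhang [3] treated the scaling limit of exponential last passage percolation. They proved the lower bound $c\tau^{4/3}$ and the upper bound $C\tau^{4/3}\exp(C|\log\tau|^{5/6})$.
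- Shen [23] proved $\operatorname{Cov}(h_r(0),h_n(0))\le Cr^{4/3}n^{-2/3}\log^{100}(n/r)$ for $c_0\le r\le n/2$. The lower bound for the polymer was left open.

The recent papers [9, 18] on flat covariances concern dependence on the spatial separation at fixed times.

### 1.2 Results

Let $\mathcal X$ and $\mathcal M$ be the maximizer and the maximum of $x\mapsto\mathcal L(x,0;0,1)$, which is the Airy$_2$ process minus a parabola. Their joint density is known explicitly [21]. For bounded Lipschitz $w$, let $f_w$ be the continuous density defined by
$$\mathbb E[w(\mathcal M);\,\mathcal X\in d\xi]=f_w(\xi)\,d\xi.$$
Thus $f:=f_1$ is the polymer endpoint density. It satisfies $f(0)>0$.

Let $p$ be the probability density proportional to $\cosh(t/2)^{-\mu}$. Let $(R(y))_{y\in\mathbb Z}$, with $R(0)=0$, consist of two independent random walks with step density $p$ conditioned to stay positive. Let $(\mathcal R(y))_{y\in\mathbb R}$ be $\sqrt2$ times a two-sided three-dimensional Bessel process started at $0$. Both are independent of everything else. For Lipschitz $u$ define
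$$\kappa_r(u)=\frac1{\alpha\beta r}\sum_{z\in\mathbb Z}\mathbb E\operatorname{Cov}\Big(u(H_r(z)),\ \log\sum_ye^{h_r(y)-R(y)}\,\Big|\,R\Big),$$
$$\kappa(u)=\int_{\mathbb R}\mathbb E\operatorname{Cov}\Big(u(\mathfrak h_1(z)),\ \max_y\{\mathfrak h_1(y)-\mathcal R(y)\}\,\Big|\,\mathcal R\Big)\,dz.$$
We will see that both converge absolutely. Write $\kappa_r$ and $\kappa$ when $u$ is the identity.

In the next two theorems, $u$ is Lipschitz and $\varphi$ has a bounded Lipschitz derivative.

**Theorem 1 (KPZ fixed point).** We have $0<\kappa<\infty$. As $\tau\downarrow0$, locally uniformly in $\xi$,
$$\operatorname{Cov}(\mathfrak h_\tau(\xi),\mathfrak h_1(0))=\big(\kappa f(\xi)+o(1)\big)\,\tau^{4/3}.$$
More generally,
$$\operatorname{Cov}\big(u(\tau^{-1/3}\mathfrak h_\tau(\xi)),\ \varphi(\mathfrak h_1(0))\big)=\big(\kappa(u)f_{\varphi'}(\xi)+o(1)\big)\,\tau.$$

So the first correction to independence in the two-time law is the product of an early-time factor and a late-time factor.

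**Theorem 2 (the polymer at all scales).**

(a) Along any sequence of integers $r\ge1$, $n$, $x$ with $n/r\to\infty$ and $x/(\beta n^{2/3})\to\xi\in\mathbb R$,
$$\frac nr\operatorname{Cov}\big(u(H_r(x)),\varphi(H_n(0))\big)-\kappa_r(u)f_{\varphi'}(\xi)\longrightarrow0.$$

(b) We have $\kappa_r(u)\to\kappa(u)$ as $r\to\infty$. Moreover $\kappa>0$, and $\kappa_r>0$ for every $r\ge 1$. In particular, uniformly in $r\ge1$,
$$\operatorname{Cov}(h_r(0),h_n(0))\sim\alpha^2\kappa_rf(0)\,\frac{r^{4/3}}{n^{2/3}}\qquad\text{as }n/r\to\infty.$$

(c) There are $c,C>0$ such that for all $1\le r\le n$,
$$c\,r^{4/3}n^{-2/3}\le\operatorname{Cov}(h_r(0),h_n(0))\le C\,r^{4/3}n^{-2/3}.$$

Let $Q_n(x)=Z(0,x;n,0)e^{-h_n(0)}$ be the quenched law of the free endpoint, and let $\mathcal X_n$ be its mode.

**Theorem 3 (the endpoint).** If $x/(\beta n^{2/3})\to\xi$, then $\beta n^{2/3}\,\mathbb EQ_n(x)\to f(\xi)$. Moreover, $Q_n(\mathcal X_n+\cdot)$ converges in law in $\ell^1(\mathbb Z)$ to $e^{-R(\cdot)}/\sum_ye^{-R(y)}$.

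The previous bound was $\mathbb EQ_n(0)\le Cn^{-2/3}\log^{10}n$, due to Shen [24], who conjectured that the logarithm can be removed. Analogues of the second statement were known for the polymer with stationary boundaries [10] and for the continuum polymer [12].

### 1.3 Method

Cut the polymer at time $r$. The early height at $x$ matters only if the free energy profile $g$ of the remaining part is nearly maximal near $x$. This picture comes from [17] and [3]. The event has probability about $(r/n)^{2/3}$, and we must compute expectations on it with relative error $o(1)$.

The main new tool is a Harnack inequality for the density of the increments of $g$ with respect to a random walk (Lemma 3.2). It shows that this density is locally bounded and locally Lipschitz in the *macroscopic* supremum norm. Random walk asymptotics for rare microscopic events therefore transfer to $g$.

Gibbs resampling goes back to [11], and was developed for this polymer in [1]. Boundedness of the analogous density for the Airy line ensemble is due to Dauvergne [13]. Our argument needs no information on the lower curves of the line ensemble.

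Unlike [23], we use the geometric RSK correspondence and the scaling limit. The sharp upper bound in Theorem 2(c) does not need the scaling limit.

## 2. Results used

Constants $c,C>0$ may change from line to line. They may depend on $\mu$ and on parameters declared fixed, such as $K_0$ below.

**(A) Tail bounds** ([4, §3.3]; see also [23, §2.2]). For fixed $K_0$, large $N$, $|y|\le K_0N^{2/3}$ and $t\ge0$,
$$\mathbb P\big(|\log Z(0,y;N,0)-\Lambda N|\ge tN^{1/3}\big)\le Ce^{-c\min(t^{3/2},\,tN^{1/3})}.\tag{2.1}$$
Let $V_t$ be the total weight of the paths from time $0$ to $\{[r,y]:|y|\le r^{2/3}\}$ that visit a position of absolute value at least $tr^{2/3}$. For all $r\ge1$ and $t\ge0$,
$$\mathbb P(\log V_0\ge\Lambda r+tr^{1/3})\le Ce^{-ct},\qquad \mathbb P(\log V_t\ge\Lambda r-ctr^{1/3})\le Ce^{-ct}.\tag{2.2}$$

In [4] the lattice is reflected, and (2.1) is centered at the shape function, which here is $\Lambda N+O(N^{1/3})$. The last bound is proved there with a loss of order $t^2r^{1/3}$, separately for paths whose free end is far from the diagonal and for the others. For bounded times, (2.2) and the case $y=0$ of (2.1) hold because $\log Y_v$ has exponential tails and $V_t=0$ for $t>1+r^{1/3}$.

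Since $Z(0,0;r,0)\le e^{h_r(0)}\le V_0$, we have
$$\sup_{r\ge1}\mathbb Ee^{c|H_r(0)|}<\infty.\tag{2.3}$$
A union bound in (2.2) shows that, with probability at least $1-Ce^{-cL}$,
$$\log Z(0,y;N,0)\le\Lambda N-c|y|N^{-1/3}\quad\text{for all }|y|\ge LN^{2/3}.\tag{2.4}$$

**(B) Scaling limit** (Zhang [27]). In law, uniformly on compact subsets of $\{s<t\}$,
$$\frac{\log Z(\lfloor sn\rfloor,\lfloor\beta n^{2/3}x\rfloor;\lfloor tn\rfloor,\lfloor\beta n^{2/3}y\rfloor)-\Lambda(t-s)n}{\alpha n^{1/3}}\Longrightarrow\mathcal L(x,s;y,t).$$
In [27] time is indexed by rows, which changes the rescaled times by $O(n^{-1/3})$.

By (2.2), the sum defining $h$ can be restricted to starting points of order $n^{2/3}$. Replacing that sum by its largest term changes the logarithm by $O(\log n)$. Hence the rescaled $h$ converges to $\mathfrak h$, locally uniformly in space, and jointly for finitely many rescaled times with positive limits.

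The maximizer $\mathcal X$ is a.s. unique [11, 21]. The joint density of $(\mathcal X,\mathcal M)$ in [21, Theorem 2] is continuous. On the line $\mathcal X=0$ it is given by a positive definite quadratic form. So the density of $\mathcal X$ is bounded below near $0$.

**(C) Geometric RSK on a staircase** ([22]; see also [6]). Let $\mathcal I=\{(i,j):i,j\ge1,\ i+j\le q\}$. There is a bijection $(y_{ij})\mapsto(t_{ij})$ of $(0,\infty)^{\mathcal I}$ that preserves volume in logarithmic coordinates and satisfies
$$\sum_{\mathcal I}\frac1{y_{ij}}=\frac1{t_{11}}+\sum_{\mathcal I}\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}},$$
where $t=0$ off $\mathcal I$. If $i+j\in\{q-1,q\}$, then $t_{ij}$ is the partition function from $(1,1)$ to $(i,j)$ with both end weights included, and
$$\prod_{0\le k<\min(i,j)}t_{i-k,j-k}=\prod_{i'\le i,\ j'\le j}y_{i'j'}.$$

**(D) Random walks.** Under $\mathbf P$, let $S$ be the two-sided walk with $S_0=0$ and step density $p$. Its step variance is $2\Psi_1(\mu/2)=2\alpha^2/\beta$. By the Sparre Andersen theorem,
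$$q_m:=\mathbf P(S_1,\dots,S_m>0)=4^{-m}\binom{2m}m\sim(\pi m)^{-1/2}.$$
For $b,m,a\ge1$, the gambler's ruin estimates [20, §5.1] give
$$\mathbf P\Big(\max_{0\le i\le m}S_i\le b\Big)\le\frac{Cb}{\sqrt m},\qquad \mathbf P\big(S\text{ goes below }-a\text{ before exceeding }b\big)\le\frac{Cb}a.\tag{2.5}$$

Let $R^{(m)}$ be the walk conditioned on $S_1,\dots,S_m>0$. Then $R^{(m)}(m\,\cdot)/\sqrt m$ converges in law to a multiple $\mathfrak m$ of the Brownian meander [7].

By Tanaka [26], each half of $R$ is a concatenation of i.i.d. copies of $(S_T-S_{T-i})_{0\le i\le T}$, where $T=\min\{i\ge1:S_i>0\}$. Finally, $R(\lfloor\beta r^{2/3}\cdot\rfloor)/(\alpha r^{1/3})\Rightarrow\mathcal R$ as $r\to\infty$ [8].

## 3. A Harnack inequality for the profile

In Sections 3–5, $N$ is large, $\ell=\lfloor N^{2/3}\rfloor$, and
$$g(y)=\log\big(Y_{[N,0]}\,Z(0,y;N,0)\big),\qquad|y|\le N.$$
Set $g=-\infty$ elsewhere. The bound (2.1) also holds for $g(y)$. For a real function $s$ on an integer interval, put
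$$\|s\|=\ell^{-1/2}\max_y|s(y)|.$$
For a set $\mathcal E$ of profiles on $[-N,N]$, let $\mathcal E^d$ be its closed $d$-neighborhood in this norm.

**Lemma 3.1 (Gibbs property).** Let $-N<a<b<N$. There is a $\sigma$-field $\mathcal G$ that determines $g$ off $(a,b)$, such that the conditional density of $(g(y))_{a<y<b}$ given $\mathcal G$ is
$$\mathcal N^{-1}\,\Omega(g)\prod_{y=a}^{b-1}p\big(g(y+1)-g(y)\big).$$
Here $\Omega$ is a positive $\mathcal G$-measurable function that is nondecreasing in each coordinate, and $\mathcal N$ is the normalizing constant.

*Proof.* After a half-turn of the lattice, the numbers $e^{g(y)}$ are the entries $t_{ij}$ in (C) with $i+j=q=2N+2$. Each cell lies in exactly one more rectangle $[1,i]\times[1,j]$ with $i+j=q$ than with $i+j=q-1$. Hence $\prod y_{ij}=\prod t_{ij}^{(-1)^{i+j}}$. The density of $(\log t_{ij})$ is therefore proportional to
$$\prod_{\mathcal I}t_{ij}^{-\mu(-1)^{i+j}}\exp\Big(-\frac1{t_{11}}-\sum_{\mathcal I}\frac{t_{i-1,j}+t_{i,j-1}}{t_{ij}}\Big).$$

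Let $\mathcal G$ be generated by the entries with $i+j\le q-2$ and by $g$ off $(a,b)$. Consider the entry $t$ on $i+j=q-1$ that is adjacent to $e^{g(y)}$ and $e^{g(y+1)}$. It occurs only in the factor $t^\mu\exp(-tD_y-c_y/t)$, where $D_y=e^{-g(y)}+e^{-g(y+1)}$ and $c_y>0$ is $\mathcal G$-measurable. Integration against $dt/t$ gives $D_y^{-\mu}\omega(c_yD_y)$, where
$$\omega(c)=\int_0^\infty t^{\mu-1}e^{-t-c/t}\,dt$$
is decreasing. Split each factor $e^{-\mu g(y)}$ equally between the two edges at $y$. Since $e^{-\mu(g(y)+g(y+1))/2}D_y^{-\mu}$ is proportional to $p(g(y+1)-g(y))$, the claim holds with $\Omega=\prod_y\omega(c_yD_y)$. ∎

We also need a bound on the convolution $p_\ell=p^{*\ell}$. Since $0\le-(\log p)''\le\mu/4$, we have $p(a+t)p(a-t)\ge e^{-\mu t^2/4}p(a)^2$. Shifting each of the $\ell$ summands by $\pm t$ and applying Cauchy–Schwarz gives
$$p_\ell(a+\ell t)\,p_\ell(a-\ell t)\ge e^{-\ell\mu t^2/4}p_\ell(a)^2.$$
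Thus $-(\log p_\ell)''\le\mu/(4\ell)$. As $p_\ell$ is even and log-concave, $-(\log p_\ell)'(a)\le\mu a_+/(4\ell)$. Therefore
$$p_\ell(a-t)\le p_\ell(a)\,e^{\mu t|a|/(4\ell)}\qquad(a\in\mathbb R,\ t\ge0).\tag{3.1}$$

Now fix $K_0$ and let $x\in I=[a,b]\subset[-K_0\ell,K_0\ell]$. Put
$$A_-(g)=g(a)-g(a-\ell),\qquad A_+(g)=g(b)-g(b+\ell),\qquad \Delta=\frac{|A_-|+|A_+|}{\sqrt\ell}.$$
By (2.1),
$$\mathbb Ee^{t\Delta(g)}\le Ce^{Ct^3}\qquad(0\le t\le c\sqrt\ell).\tag{3.2}$$

Apply Lemma 3.1 on $(a-\ell,b+\ell)$. Given $v\in\mathbb R$ and a path $s$ on $I-x$ with $s(0)=0$, build a profile $\tilde g$ as follows. It equals $v+s(\cdot-x)$ on $I$, and equals $g$ off $(a-\ell,b+\ell)$. The two remaining flanks are filled with independent random walk bridges, whose expectation we denote by $\mathbf E^{\rm br}$. For a measurable function $\Phi\ge0$ of the profile, define
$$\rho_I(s,\Phi)=\mathbb E\Big[\mathcal N^{-1}\int_{\mathbb R}p_\ell(A_-(\tilde g))\,p_\ell(A_+(\tilde g))\,\mathbf E^{\rm br}[\Omega(\tilde g)\Phi(\tilde g)]\,dv\Big].$$
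By Lemma 3.1, for every measurable function $\Theta\ge0$ of a path on $I-x$,
$$\mathbb E\big[\Phi(g)\,\Theta(g(x+\cdot)-g(x))\big]=\mathbf E\big[\rho_I(S,\Phi)\,\Theta(S)\big].\tag{3.3}$$
In particular, $\rho_I(\cdot,1)$ is the density of the increments of $g$ with respect to the walk.

**Lemma 3.2 (Harnack inequality).** Let $\|s-s'\|\le d$. Suppose that $\Phi(g_1)e^{\mu d\Delta(g_2)}\le\Phi'(g_2)$ for all profiles with $\|g_1-g_2\|\le2d$. Then $\rho_I(s,\Phi)\le\rho_I(s',\Phi')$.

*Proof.* Compare the profile $g_1$ built from $(v,s)$ with the profile $g_2$ built from $(v+d\sqrt\ell,s')$. On $I$ we have
$$0\le g_2-g_1\le2d\sqrt\ell.$$

Efron's theorem [15] says that independent log-concave variables, conditioned on their sum, are jointly stochastically increasing in that sum. So we can couple the bridges in such a way that, read from the outer end of a flank, each increment of $g_2$ is at least that of $g_1$. The displayed inequality then holds everywhere.

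It follows that $\Omega(g_1)\le\Omega(g_2)$. Also, by (3.1),
$$p_\ell(A_-(g_1))\,p_\ell(A_+(g_1))\le e^{\mu d\Delta(g_2)}\,p_\ell(A_-(g_2))\,p_\ell(A_+(g_2)).$$
Use the hypothesis on $\Phi'$, integrate over $v$, and take expectations. ∎

**Corollary 3.3.** Fix $K_0$ and $M\ge1$. The following hold for large $N$, uniformly in $I$, $x$ and $\|s\|,\|s'\|\le M$.

(a) For every measurable $\mathcal E$, $\ \rho_I(s,\mathbf 1_{\mathcal E})\le C\,\mathbb P(g\in\mathcal E^{4M})^{1/2}$.

(b) If $0\le\Phi\le1$ is $1$-Lipschitz for $\|\cdot\|$, then $|\rho_I(s,\Phi)-\rho_I(s',\Phi)|\le C\|s-s'\|$.

(c) For $|y|<K_0\ell$, $\ \mathbb P(|g(y+1)-g(y)|>\sqrt\ell)\le Ce^{-c\ell^{1/10}}$.

*Proof.* By Donsker's theorem, the walk on $I-x$ satisfies $\|S\|\le1$ with probability at least $c$. Apply Lemma 3.2 with $d=2M$ and $s'=S$, integrate over this event, and use (3.3). This gives
$$\rho_I(s,\Phi)\le C\,\mathbb E\Phi'(g)\tag{3.4}$$
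whenever $\Phi,\Phi'$ satisfy the hypothesis of that lemma with $d=2M$. The constant in (3.4) does not depend on $M$.

(a) Take $\Phi'=\mathbf 1_{\mathcal E^{4M}}e^{2\mu M\Delta}$, and use Cauchy–Schwarz and (3.2).

(b) By (a) we may assume $d=\|s-s'\|\le1$. Lemma 3.2 then applies with $\Phi'=\Phi+3de^{\mu\Delta}$. Since $\Delta$ is $4$-Lipschitz, (3.4) and (3.2) give $\rho_I(s',e^{\mu\Delta})\le C$. So $\rho_I(s,\Phi)\le\rho_I(s',\Phi)+Cd$. Now exchange $s$ and $s'$.

(c) Use (3.4) with $I=\{y,y+1\}$ and $M=\ell^{1/10}$. It gives $\rho_I(s,1)\le Ce^{C\ell^{3/10}}$ for $\|s\|\le\ell^{1/10}$, while $\mathbf P(|S_1|>\sqrt\ell)\le Ce^{-c\sqrt\ell}$. Increments larger than $\ell^{1/10}\sqrt\ell$ are controlled by (2.1). ∎

## 4. Near-maxima at a prescribed location

For an integer $k\ge1$, let
$$\mathcal B_x(k)=\Big\{\max_{|y|\le\ell}g(x+y)\le\max_{|y|\le k}g(x+y)+\sqrt k\Big\}.$$
The next estimate lets us discard macroscopically unlikely events while keeping the factor $k/\ell$. This is what avoids logarithmic losses.

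**Proposition 4.1.** Fix $K_0$. For large $N$, all $|x|\le K_0\ell$, all $k\ge1$ and every measurable $\mathcal E$,
$$\mathbb P(\mathcal B_x(k),\ g\in\mathcal E)\le C\,\frac k\ell\,\mathbb P(g\in\mathcal E^8)^{1/2}+C\ell^{-2}.$$

*Proof.* We may assume $k\le\ell/2$. For a path $s$ with $s(0)=0$, let $\sigma_\pm$ be the first $i\ge1$ with $|s(\pm i)|>\sqrt\ell$, capped at $\ell$. Let $\mathcal A$ be the set of paths for which
$$\max_{|y|\le k}|s(y)|>\tfrac12\sqrt\ell\qquad\text{or}\qquad\max_{-\sigma_-\le y\le\sigma_+}s(y)\le\max_{|y|\le k}s(y)+\sqrt k.$$
Membership in $\mathcal A$ is determined by the path on $[-\sigma_-,\sigma_+]$. On $\mathcal B_x(k)$, the path $g(x+\cdot)-g(x)$ belongs to $\mathcal A$.

We claim that $\mathbf P(S\in\mathcal A)\le Ck/\ell$. The first alternative is covered by Kolmogorov's inequality. Otherwise, condition on $S$ in $[-k,k]$ and put
$$b=2\max_{|y|\le k}|S_y|+\sqrt k.\tag{4.1}$$
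Each of the two independent continuations must run for $\ell/2$ steps or move by $\sqrt\ell/2$, without rising by more than $b$. By (2.5), each does so with probability at most $Cb/\sqrt\ell$; this is trivial if $b>\sqrt\ell/2$. Since $\mathbf Eb^2\le Ck$, the claim follows.

By Corollary 3.3(c), outside an event of probability $C\ell^{-2}$, all steps of $g$ within distance $\ell$ of $x$ have size at most $\sqrt\ell$. The stopped path then has norm at most $2$. On $\{\sigma_-=i,\sigma_+=j\}$, apply (3.3) with $I=[x-i,x+j]$ and Corollary 3.3(a) with $M=2$. Summing over $i,j$ gives the bound $C\,\mathbb P(g\in\mathcal E^8)^{1/2}\,\mathbf P(S\in\mathcal A)$. ∎

For integers $L,M\ge1$, let $\mathcal E_x=\mathcal E_x(L,M)$ be the set of profiles that violate at least one of the conditions
$$
\begin{aligned}
g(x+y)-g(x)&\le-(\ell|y|)^{1/4}&&\text{for all }|y|>L\ell,\\
|g(x+y)-g(x)|&\le M\sqrt\ell&&\text{for all }|y|\le2L\ell.
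\end{aligned}
$$
We can make $\mathbb P(g\in\mathcal E_x^8)$ arbitrarily small for large $N$, uniformly in $|x|\le K_0\ell$. First choose $L$ using (2.1) and (2.4), and then choose $M$ using the tightness in (B). By Proposition 4.1, for every $\varepsilon>0$ there are therefore $L,M$ such that, for large $N$,
$$\mathbb P(\mathcal B_{x'}(k),\ g\in\mathcal E_x)\le\varepsilon k/\ell\qquad(k\ge1,\ |x|,|x'|\le K_0\ell).\tag{4.2}$$

Call $\gamma:\mathbb Z\to[-\infty,\infty)$ *admissible* if $\gamma\not\equiv-\infty$ and $\gamma(y)/\log|y|\to-\infty$ as $|y|\to\infty$. Given an integer scale $\lambda\ge1$ and an integer $K\ge1$, define
$$J(\gamma)=\min\Big\{j\in\{1,2,\dots\}:\ \max_{|y|\le j\lambda}\gamma(y)\ge\max\gamma-j\sqrt\lambda\Big\},$$
$$\mathcal T_K=\big\{\gamma:\ \gamma(y)>\max\gamma-(\lambda|y|)^{1/4}\text{ for some }|y|>K\lambda\big\}.$$
So $J$ is small when there is a near-maximum close to $0$, and $\mathcal T_K$ says that there is a distant near-maximum. Let $\gamma^K$ equal $\gamma$ on $[-K\lambda,K\lambda]$ and $-\infty$ elsewhere. If $\gamma\notin\mathcal T_K$, its maximum is attained in this interval, and so $J(\gamma)\le K$.

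**Proposition 4.2.** Fix $K_0$ and write $\gamma=g(x+\cdot)$. For large $N$, all $|x|\le K_0\ell$, $1\le\lambda\le\ell$ and $j\ge1$,
$$\mathbb P(J(\gamma)\le j)\le Cj^2\lambda/\ell.\tag{4.3}$$
For each fixed $j$, with the supremum over the same $x$ and $\lambda$,
$$\lim_{K\to\infty}\limsup_{N\to\infty}\ \sup_{x,\lambda}\ \frac\ell\lambda\,\mathbb P(J(\gamma)\le j,\ \gamma\in\mathcal T_K)=0.\tag{4.4}$$

*Proof.* Put $k=j^2\lambda$. The event $J(\gamma)\le j$ implies $\mathcal B_x(k)$, so Proposition 4.1 gives (4.3).

For (4.4), fix $\varepsilon$, take $L,M$ from (4.2), and put $m=L\ell$. Let $K\ge2j^2$. Suppose that $J(\gamma)\le j$, $\gamma\in\mathcal T_K$ and $g\notin\mathcal E_x$. Since $\lambda\le\ell$, no $y$ with $|y|>m$ can witness $\mathcal T_K$. Let $s=\gamma-\gamma(0)$ on $[-2m,2m]$, and let $s^*=\max_{|y|\le k}s(y)$. Then $\|s\|\le M$, and
$$\max s\le s^*+\sqrt k,\qquad s(y)>s^*-(\lambda|y|)^{1/4}\ \text{ for some }K\lambda<|y|\le m.\tag{4.5}$$

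We bound the probability of (4.5) for the walk. By symmetry take $y>0$, with $t<y\le2t$ and $t=2^iK\lambda<m$. Condition on $S$ in $[-k,k]$, and define $b$ by (4.1). Three things must happen.

1. The left continuation rises by at most $b$ during $m$ steps.
2. The right continuation rises by at most $b$ during $t-k\ge t/2$ steps.
3. After the first time in $(t,m]$ at which it exceeds $s^*-(2\lambda t)^{1/4}$, the walk rises by at most $\sqrt k+(2\lambda t)^{1/4}$ during $m$ further steps.

By (2.5) and the strong Markov property, the probability of (4.5) is at most
$$C\sum_{t=2^iK\lambda,\ i\ge0}\frac{\mathbf Eb^2}{\sqrt{mt}}\cdot\frac{\sqrt k+(\lambda t)^{1/4}}{\sqrt m}\le C_j\,\frac\lambda\ell\,K^{-1/4}.$$
Corollary 3.3(a) transfers this bound to $g$, with a constant depending on $L$ and $M$. By (4.2), the $\limsup$ in (4.4) is at most $\varepsilon j^2+C_{j,L,M}K^{-1/4}$. Let $K\to\infty$ and then $\varepsilon\to0$. ∎

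## 5. The local limit theorem

Let $\mathcal X_N$ be the a.s. unique maximizer of $g$, and let $\mathcal M_N=(\max g-\Lambda N)/(\alpha N^{1/3})$. By (B) and (2.4),
$$\big(\mathcal X_N/(\beta N^{2/3}),\ \mathcal M_N\big)\Longrightarrow(\mathcal X,\mathcal M).\tag{5.1}$$

Throughout this section $N\to\infty$, and $x=x_N$ satisfies $x/(\beta N^{2/3})\to\xi$. The functions $w_N$ are uniformly bounded, uniformly Lipschitz, and converge pointwise to $w$.

**Proposition 5.1.** The density $f_w$ has a continuous version. Let $k=k_N=o(\ell)$, and let $\chi_N$ be uniformly bounded measurable functions of a path on $[-k,k]$. Then
$$\beta N^{2/3}\,\mathbb E\big[w_N(\mathcal M_N)\,\chi_N(g(x)-g(x+\cdot));\ \mathcal X_N=x\big]-f_w(\xi)\,\mathbb E\chi_N(R)\longrightarrow0.$$

Since the sequences are arbitrary, the convergence is uniform over such $\chi_N$ and locally uniform in the rescaled location.

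*Proof.* **Step 1: a coupling.** Let $1\le k=o(m)$. We couple $R^{(m)}$ with one half of $R$ and with a meander $\mathfrak m$ *independent of $R$*, so that

- $R^{(m)}=R$ on $[0,k]$ with probability tending to one;
- $R^{(m)}(m\,\cdot)/\sqrt m-\mathfrak m\to0$ uniformly, in probability.

Call the endpoints of the pieces in Tanaka's construction renewals. Reverse a walk for which $m$ is an ascending ladder time. This shows that $m$ is a renewal with probability $q_m$, and that on this event $R|_{[0,m]}$ has conditional law $R^{(m)}$.

Let $T_k$ be the first renewal at or after $k$. A piece is longer than $t$ with probability $q_t$. So for $t>k$,
$$\mathbb P(T_k>t)=\sum_{i<k}q_iq_{t-i}\le C\sqrt{k/(t-k)}.$$
Hence $T_k/m\to0$ in probability.

On $\{T_k=t\}$ with $t\le m$, conditioning on a renewal at $m$ multiplies the law of the path stopped at $T_k$ by $q_{m-t}/q_m\ge1$. So the conditioned and unconditioned stopped paths can be coupled to agree whenever $T_k\le m$.

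Given its stopped path, of length $t$, the conditioned walk continues as a fresh copy of $R^{(m-t)}$. Take these copies from an independent Skorokhod coupling in which they converge, after rescaling, to $\mathfrak m$. The initial segment has length $o(m)$, so it has height $o(\sqrt m)$ in probability, by tightness of the rescaled $R^{(m)}$. This gives the coupling.

**Step 2: moving the maximizer.** By linearity, assume that $0\le w_N\le1$. Put
$$a_N(x,\chi)=\ell\,\mathbb E\big[w_N(\mathcal M_N)\,\chi(g(x)-g(x+\cdot));\ \mathcal X_N=x\big].$$
We claim that for every integer sequence $z=o(\ell)$,
$$a_N(x+z,\chi_N)-a_N(x,1)\,\mathbb E\chi_N(R)\longrightarrow0.\tag{5.2}$$

Fix $\varepsilon$ and take $L,M$ from (4.2). Put $m=2L\ell$, $I=[x-m,x+m]$, and
$$G_N(s)=\min\{1,(M+1-\|s\|)_+\}\ \rho_I\big(s,w_N(\mathcal M_N)\big).$$
Here $w_N(\mathcal M_N)$ is viewed as a function of the profile, and as such it is uniformly Lipschitz for $\|\cdot\|$. By Corollary 3.3, the functions $G_N$ are uniformly bounded and uniformly Lipschitz for $\|\cdot\|$.

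Off $\mathcal E_x$, the cutoff in $G_N$ equals $1$, and the maximizer of $g$ on $I$ is the global maximizer. If either maximizer equals $x+z$, then $\mathcal B_{x+z}(1)$ occurs. Thus (4.2) and (3.3) give
$$a_N(x+z,\chi_N)=\ell\,\mathbf E\Big[G_N(S)\,\chi_N(S_z-S_{z+\cdot});\ \operatorname*{argmax}_{[-m,m]}S=z\Big]+O(\varepsilon).$$

The event on the right has probability $q_{m-z}q_{m+z}\sim1/(\pi m)$. Given this event, the two walks $(S_z-S_{z\pm i})_{i\ge0}$ are independent copies of $R^{(m\mp z)}$. Apply Step 1 to both, with meanders $\mathfrak m_\pm$, and set $\bar S_{\pm i}=-\sqrt m\,\mathfrak m_\pm(i/m)$. Since $z=o(m)$, we have $\|S-\bar S\|\to0$ in probability. Therefore
$$a_N(x+z,\chi_N)=\frac1{2\pi L}\,\mathbb EG_N(\bar S)\ \mathbb E\chi_N(R)+o(1)+O(\varepsilon).$$
The factor $\mathbb EG_N(\bar S)$ depends on neither $z$ nor $\chi_N$. Comparing with the case $z=0$, $\chi_N=1$ and letting $\varepsilon\to0$ proves (5.2).

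**Step 3: identification.** The functions $\zeta\mapsto\beta\,a_N(\lfloor\beta N^{2/3}\zeta\rfloor,1)$ are locally uniformly bounded, by Proposition 4.1. They are asymptotically equicontinuous on compact sets, by (5.2). Every subsequence therefore has a further subsequence that converges locally uniformly to a continuous function. By (5.1), each such limit is a density of $\mathbb E[w(\mathcal M);\mathcal X\in d\zeta]$. This identifies the limit as $f_w$, and (5.2) with $z=0$ finishes the proof. ∎

Let $\mathsf N$ be the sum over $z\in\mathbb Z$ of the laws of $-R(\cdot+z)$. The estimates of Proposition 4.2 pass to this infinite measure:
$$\mathsf N(J\le j)\le Cj^2\lambda,\qquad\lim_{K\to\infty}\ \sup_{\lambda\ge1}\ \lambda^{-1}\,\mathsf N(\{J\le j\}\cap\mathcal T_K)=0.\tag{5.3}$$
To see this, fix $\lambda$. Once the location of the maximum is specified, both events are increasing unions of events that depend on finitely many increments. Apply Proposition 5.1 with $w=1$ at finitely many fixed locations, and then use monotone convergence. For either event $\mathcal A$ this gives
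$$f(0)\,\mathsf N(\mathcal A)\le\liminf_N\beta N^{2/3}\,\mathbb P(g\in\mathcal A).$$
Since $f(0)>0$, (5.3) follows. The term $z=0$, with $\lambda=j=1$, shows that a.s. $R(y)\ge|y|^{1/4}$ for all large $|y|$. So $-R$ is admissible.

**Proposition 5.2.** Let $\lambda=\lambda_N=o(\ell)$. Let $\psi=\psi_N$ be measurable functions of an admissible profile, invariant under adding constants. Suppose that
$$|\psi(\gamma)|\le Ce^{-cJ(\gamma)}\ \text{ for all }\gamma,\qquad|\psi(\gamma)-\psi(\gamma^K)|\le\varepsilon_K\ \text{ for }\gamma\notin\mathcal T_K,\tag{5.4}$$
where $C$, $c$ and the sequence $\varepsilon_K\to0$ do not depend on $N$. Then $\int|\psi|\,d\mathsf N\le C\lambda$, and
$$\frac{\beta N^{2/3}}\lambda\,\mathbb E\big[w_N(\mathcal M_N)\,\psi(g(x+\cdot))\big]-\frac{f_w(\xi)}\lambda\int\psi\,d\mathsf N\longrightarrow0.$$

*Proof.* The first claim follows from (5.3). Put $\eta_K=\min\{e^{-cJ},\ \mathbf 1_{\mathcal T_K}+\varepsilon_K\}$. For every $j$,
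$$\eta_K\le\sum_{i>j}e^{-ci}\mathbf 1_{\{J\le i\}}+\mathbf 1_{\{J\le j\}\cap\mathcal T_K}+\varepsilon_K\mathbf 1_{\{J\le j\}}.$$
Use (4.3), (4.4) and (5.3), letting $K\to\infty$ and then $j\to\infty$. This gives
$$\lim_K\limsup_N\frac\ell\lambda\,\mathbb E\eta_K(g(x+\cdot))=0,\qquad\lim_K\ \sup_\lambda\frac1\lambda\int\eta_K\,d\mathsf N=0.\tag{5.5}$$

Let $\psi^K(\gamma)=\psi(\gamma^K)$ if $\gamma$ attains its maximum in $[-K\lambda,K\lambda]$, and let $\psi^K(\gamma)=0$ otherwise. In the first case $J(\gamma^K)=J(\gamma)$. Hence
$$|\psi-\psi^K|\le C\eta_K.\tag{5.6}$$

It therefore suffices to treat $\psi^K$ for fixed $K$. On $\{\mathcal X_N=x+z\}$ with $|z|\le K\lambda$, the value $\psi^K(g(x+\cdot))$ is a bounded function of the increments of $g$ within distance $2K\lambda=o(\ell)$ of the maximizer. Apply Proposition 5.1 at each of these $2K\lambda+1$ locations. The errors are uniformly $o(1)$, so their sum divided by $\lambda$ tends to zero. ∎

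## 6. Locality of the early height

Let $r\ge1$ and $\lambda=\lfloor r^{2/3}\rfloor$. For a deterministic admissible $\gamma$, put
$$F(\gamma)=\frac{\log\sum_ye^{h_r(y)+\gamma(y)}-\max\gamma-\Lambda r}{\alpha r^{1/3}}.$$

**Lemma 6.1.** There are $c$, $C$, $C_K$ and $\varepsilon_K\to0$, independent of $r$ and $\gamma$, with the following properties.

(a) For $1$-Lipschitz $u$ and $v$, $\ |\operatorname{Cov}(u(H_r(0)),v(F(\gamma)))|\le Ce^{-cJ(\gamma)}$.

(b) If $\gamma\notin\mathcal T_K$, then $\|F(\gamma)-F(\gamma^K)\|_{L^2}\le\varepsilon_K$.

(c) If $\gamma^K\not\equiv-\infty$, then $\|F(\gamma^K)\|_{L^4}\le C_K$.

*Proof.* Let $\delta=c_0r^{-1/3}$, with $c_0\le1$ small. For a random variable $A\ge0$ put
$$\langle A\rangle=\mathbb E\big[(Ae^{-\Lambda r})^\delta\big].$$
This is countably subadditive in $A$. By (2.2) and Cauchy–Schwarz, $\langle V_t\rangle\le Ce^{-ct}$.

Let $U$ have the law of $h_r(0)$, with arbitrary dependence on $A$. From $\log(1+a)\le(4/\delta)a^{\delta/4}$, Cauchy–Schwarz and (2.3), we get
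$$r^{-1/3}\,\|\log(1+Ae^{-U})\|_{L^2}\le C\langle A\rangle^{1/4}.\tag{6.1}$$

Let $B_j$ be the set of vertices with position in $[-j\lambda,j\lambda]$. Among paths from time $0$ to time $r$, let $W_j$ be the total weight of those that meet $B_j$. Let $W_j'$ be the total weight of those that meet both $B_j$ and the complement of $B_{2j}$.

Group the paths by a block $[(i-1)\lambda,(i+1)\lambda]$ containing their final position. A path counted in $W_j$ reaches distance at least $(|i|-j)_+\lambda$ from $i\lambda$. A path counted in $W_j'$ also reaches distance at least $j\lambda/2$ from $i\lambda$. By translation invariance and subadditivity,
$$\langle W_j\rangle\le Cj,\qquad\langle W_j'\rangle\le Ce^{-cj}.\tag{6.2}$$

Normalize so that $\max\gamma=\gamma(y^*)=0$. Then $F(\gamma)\ge H_r(y^*)$ and $\langle\sum_ye^{h_r(y)+\gamma(y)}\rangle\le C\sum_ye^{\delta\gamma(y)}<\infty$. So $F(\gamma)\in L^2$.

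(c) The variable $F(\gamma^K)$ is at least the value of $H_r$ at a maximizer of $\gamma^K$. It is at most $(\log W_K-\Lambda r)/(\alpha r^{1/3})$. Use (2.3) and (6.2).

(b) The terms with $|y|>K\lambda$ contribute at most $A=\sum_{i\ge K}e^{-i^{1/4}\sqrt\lambda}\,W_{i+1}$ to the sum in $F(\gamma)$. The others contribute at least $e^{h_r(y^*)}$. Since $\langle A\rangle\le C\sum_{i\ge K}ie^{-ci^{1/4}}$, the claim follows from (6.1).

(a) Write $X=u(H_r(0))$ and $G=v(F(\gamma))$. Let $X_j$ and $G_j$ be their conditional expectations given the weights in $B_j$.

Let $h'$ be obtained from $h_r$ by resampling the weights outside $B_{2j}$. Then $e^{h_r(0)}\le e^{h'(0)}+W_j'$. The difference $h_r(0)-h'(0)$ is symmetric, so (6.1) and (6.2) bound its $L^2$ norm by $Cr^{1/3}e^{-cj}$. With Jensen's inequality and (2.3), this gives
$$\|X-X_j\|_{L^2}\le Ce^{-cj}\qquad(j\ge1).$$

Next let $h''$ be obtained from $h_r$ by resampling the weights inside $B_j$. Then
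$$\sum_ye^{h_r(y)+\gamma(y)}\le\sum_ye^{h''(y)+\gamma(y)}+A$$
with $A=W_j$, and the sum on the right is at least $e^{h''(y^*)}$. If $J(\gamma)>2j$, then $\gamma<-2j\sqrt\lambda$ on $[-2j\lambda,2j\lambda]$, so we may instead take $A=e^{-2j\sqrt\lambda}W_j+W_j'$. Symmetry, (6.1), (6.2) and Jensen's inequality give
$$\|G_j-\mathbb EG\|_{L^2}\le Cj\ \text{ for all }j\ge1,\qquad\|G_j-\mathbb EG\|_{L^2}\le Ce^{-cj}\ \text{ if }J(\gamma)>2j.$$

Finally,
$$\operatorname{Cov}(X,G)=\operatorname{Cov}(X_j,G_j)+\sum_{i\ge j}\operatorname{Cov}(X_{i+1}-X_i,\,G_{i+1}).$$
Take $j=\max\{1,\lfloor(J(\gamma)-1)/2\rfloor\}$ and apply Cauchy–Schwarz to each term. ∎

## 7. Proofs of the theorems

Fix $u$ and $\varphi$, and keep $\lambda=\lfloor r^{2/3}\rfloor$. Put
$$\psi_r(\gamma)=\operatorname{Cov}\big(u(H_r(0)),F(\gamma)\big).$$
By Lemma 6.1 and (2.3), $\psi_r$ satisfies (5.4) uniformly in $r$. By spatial stationarity of $h_r$,
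$$\kappa_r(u)=\frac1{\beta r^{2/3}}\int\psi_r\,d\mathsf N.\tag{7.1}$$
So the series defining $\kappa_r(u)$ converges absolutely and is bounded in $r$.

### Proof of Theorem 2(a)

Put $N=n-r$, $\theta=(r/n)^{1/3}$ and $Y=Y_{[n,0]}$. Let $g(y)=\log(Y\,Z(r,y;n,0))$ and $\gamma=g(x+\cdot)$. This $g$ has the law studied in Sections 3–5, and $\lambda=o(\ell)$. The pair $(g,Y)$ is independent of $h_r$, and $Y$ is independent of the increments of $g$.

Cut the paths at time $r$. With $F$ formed from $h_r(x+\cdot)$, this gives
$$H_n(0)=m_0+\theta F(\gamma),\qquad m_0=(N/n)^{1/3}\mathcal M_N-\frac{\log Y}{\alpha n^{1/3}}.$$
By independence, the covariance in the theorem equals $\theta\,\mathbb E\,\Xi$, where
$$\Xi=\operatorname{Cov}\big(u(H_r(x)),\ \theta^{-1}\varphi(m_0+\theta F(\gamma))\ \big|\ g,Y\big).$$
Lemma 6.1(a) gives $|\Xi|\le Ce^{-cJ(\gamma)}$. With (4.3), this already proves the sharp upper bound.

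Let $w_N(t)=\varphi'((N/n)^{1/3}t)$, so that $w_N\to\varphi'$. Suppose $\gamma\notin\mathcal T_K$. Replace $F(\gamma)$ by $F(\gamma^K)$ using Lemma 6.1(b), and expand $\varphi$ to first order at $m_0$. Lemma 6.1(c) bounds the remainder, and we obtain
$$|\Xi-w_N(\mathcal M_N)\psi_r(\gamma)|\le C\varepsilon_K+C_K\theta(1+|\log Y|).$$
For every $\gamma$, the left side is also at most $Ce^{-cJ(\gamma)}$. Since $\gamma\notin\mathcal T_K$ implies $J(\gamma)\le K$, it follows that
$$\mathbb E|\Xi-w_N(\mathcal M_N)\psi_r(\gamma)|\le C\,\mathbb E\eta_K(\gamma)+C_K\theta\,\mathbb P(J(\gamma)\le K).$$
By (5.5), (4.3) and $\theta\to0$, the left side is $o(\lambda/\ell)$. Proposition 5.2 and (7.1) now give
$$\mathbb E\,\Xi=(r/N)^{2/3}\big(\kappa_r(u)f_{\varphi'}(\xi)+o(1)\big).$$
Multiply by $\theta$ and use $N/n\to1$. ∎

### Proof of Theorem 2(b)

*Convergence.* Put $k_r(\zeta)=\mathbb E\psi_r(-R(\cdot+\lfloor\beta r^{2/3}\zeta\rfloor))$, so that $\kappa_r(u)=\int k_r(\zeta)\,d\zeta$. Define $k_r^K$ in the same way from $\psi_r^K$. By (5.5) and (5.6),
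$$\delta_K:=\sup_r\|k_r-k_r^K\|_{L^1(\mathbb R)}\longrightarrow0.$$

Use a Skorokhod coupling in which the rescaled copies of $R$ converge a.s. to $\mathcal R$. Fix $K$ and $|\zeta|<K/\beta$. By (B), with uniform integrability from (2.3) and Lemma 6.1(c), the variable averaged in $k_r^K(\zeta)$ converges a.s. to
$$\operatorname{Cov}\Big(u(\mathfrak h_1(0)),\ \max_{|y|\le K/\beta}\{\mathfrak h_1(y)-\mathcal R(y+\zeta)\}\ \Big|\ \mathcal R\Big).\tag{7.2}$$
By Lemma 6.1(a), all these quantities are bounded by a constant independent of $r$ and $K$. Let $k^K(\zeta)$ be the mean of (7.2) for $|\zeta|<K/\beta$, and $0$ otherwise. Then $k_r^K\to k^K$ in $L^1(\mathbb R)$.

As $K\to\infty$, the maximum in (7.2) increases to the maximum over $\mathbb R$. That maximum is conditionally square integrable. Indeed, $\mathfrak h_1$ is stationary, $\max_{[0,1]}\mathfrak h_1$ has an exponential moment by (2.2), and a.s. $\mathcal R(y)\ge|y|^{1/4}$ for large $|y|$. By bounded convergence and stationarity, $k^K$ converges pointwise to the integrand $k$ in the definition of $\kappa(u)$.

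We have $\|k^K-k^{K'}\|_{L^1}\le\delta_K+\delta_{K'}$, so Fatou's lemma gives $\|k^K-k\|_{L^1}\le\delta_K$. Hence $k\in L^1$ and $k_r\to k$ in $L^1$. This proves that $\kappa_r(u)\to\kappa(u)$.

*Positivity.* By the Harris inequality, two increasing functions $X,X'$ of the weights satisfy
$$\mathbb P(X>a,X'>b)\ge\mathbb P(X>a)\,\mathbb P(X'>b)\qquad\text{for all }a,b.$$
This property passes to weak limits. The covariance is the integral over $(a,b)$ of the difference of the two sides. So a square integrable pair with this property has positive covariance unless it is independent.

Suppose also that $X$ is unbounded above and that $X'\ge X+U$, with $U$ finite and independent of $X$. Then $\mathbb P(X'>b\mid X>a)\to1$ as $a\to\infty$, for every $b$. So the pair is not independent, and its covariance is positive.

This applies, conditionally on $R$ or $\mathcal R$, to every covariance in the definitions of $\kappa_r$ and $\kappa$, with $U=-R(z)$ or $U=-\mathcal R(z)$. Thus $\kappa_r>0$ and $\kappa>0$. The displayed asymptotic relation follows from part (a), since $\inf_r\kappa_r>0$ and $f(0)>0$. ∎

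### Proof of Theorem 2(c)

The positivity argument gives $\operatorname{Cov}(h_r(0),h_n(0))>0$, with $U=\log Z(r,0;n,0)$. It also gives $\operatorname{Cov}(\mathfrak h_\tau(0),\mathfrak h_1(0))>0$, with $U=\mathcal L(0,\tau;0,1)$. For equal times take $U=0$.

It suffices to show that every sequence of pairs $1\le r\le n$ has a subsequence along which $(n/r)\operatorname{Cov}(H_r(0),H_n(0))$ stays in a compact subset of $(0,\infty)$. After passing to a subsequence, there are three cases.

- The pair $(r,n)$ is constant. Use positivity.
- We have $n/r\to\infty$. Use parts (a) and (b).
- We have $n\to\infty$ and $r/n\to\tau\in(0,1]$. By (B) and (2.3), the quantity converges to $\tau^{-4/3}\operatorname{Cov}(\mathfrak h_\tau(0),\mathfrak h_1(0))\in(0,\infty)$. ∎

### Proof of Theorem 1

Let $\tau_i\to0$ and $\xi_i\to\xi$. Put $r_i=\lfloor\tau_in_i\rfloor$ and $x_i=\lfloor\beta n_i^{2/3}\xi_i\rfloor$. By (B) and (2.3), we can choose $n_i$ so large that $r_i\to\infty$ and
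$$\Big|\operatorname{Cov}\big(u(H_{r_i}(x_i)),\varphi(H_{n_i}(0))\big)-\operatorname{Cov}\big(u(\tau_i^{-1/3}\mathfrak h_{\tau_i}(\xi_i)),\varphi(\mathfrak h_1(0))\big)\Big|\le\tau_i^2.$$
By Theorem 2(a) and (b), the second covariance divided by $\tau_i$ tends to $\kappa(u)f_{\varphi'}(\xi)$. Since the sequences were arbitrary and $f_{\varphi'}$ is continuous, the convergence is locally uniform. Taking $u$ and $\varphi$ to be the identity gives the first formula. ∎

### Proof of Theorem 3

Take $N=n$, $\lambda=1$, $w=1$ and $\psi(\gamma)=e^{\gamma(0)}/\sum_ye^{\gamma(y)}$. Then $Q_n(x)=\psi(g(x+\cdot))$. We have $\psi\le e^{1-J}$, and (5.4) holds with $\varepsilon_K=\sum_{|y|>K}e^{-|y|^{1/4}}$. Also $\int\psi\,d\mathsf N=1$. Proposition 5.2 gives the first statement.

For the second, sum Proposition 5.1 over $|x|\le K_0\ell$, and let $K_0\to\infty$ using (5.1). This shows that $g(\mathcal X_n)-g(\mathcal X_n+\cdot)$ converges to $R$ in finite-dimensional distributions. Summing (4.4) in the same way, with $\lambda=j=1$, gives
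$$\lim_{K\to\infty}\liminf_{n\to\infty}\mathbb P\big(g(\mathcal X_n+y)\le g(\mathcal X_n)-|y|^{1/4}\text{ for all }|y|>K\big)=1.$$
Hence $e^{g(\mathcal X_n+\cdot)-g(\mathcal X_n)}$ converges in law to $e^{-R}$ in $\ell^1(\mathbb Z)$. Normalizing gives the claim. ∎

## References

1. G. Barraquand, I. Corwin, E. Dimitrov, *Spatial tightness at the edge of Gibbsian line ensembles*, Comm. Math. Phys. 397 (2023).
2. R. Basu, S. Ganguly, *Time correlation exponents in last passage percolation*, in: In and Out of Equilibrium 3, Birkhäuser, 2021.
3. R. Basu, S. Ganguly, L. Zhang, *Temporal correlation in last passage percolation with flat initial condition via Brownian comparison*, Comm. Math. Phys. 383 (2021).
4. R. Basu, T. Seppäläinen, X. Shen, *Temporal correlation in the inverse-gamma polymer*, Comm. Math. Phys. 405 (2024); arXiv:2305.11086.
5. R. Basu, X. Shen, *Time correlations in KPZ models with diffusive initial conditions*, arXiv:2308.03473.
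6. E. Bisi, N. Zygouras, *Point-to-line polymers and orthogonal Whittaker functions*, Trans. Amer. Math. Soc. 371 (2019).
7. E. Bolthausen, *On a functional central limit theorem for random walks conditioned to stay positive*, Ann. Probab. 4 (1976).
8. A. Bryn-Jones, R. A. Doney, *A functional limit theorem for random walk conditioned to stay non-negative*, J. London Math. Soc. 74 (2006).
9. L. Chen, F. Pu, *Two-time spatial decorrelation for the flat KPZ fixed point*, arXiv:2607.17113.
10. F. Comets, V.-L. Nguyen, *Localization in log-gamma polymers with boundaries*, Probab. Theory Related Fields 166 (2016).
11. I. Corwin, A. Hammond, *Brownian Gibbs property for Airy line ensembles*, Invent. Math. 195 (2014).
12. S. Das, W. Zhu, *Localization of the continuum directed random polymer*, arXiv:2203.03607.
13. D. Dauvergne, *Wiener densities for the Airy line ensemble*, arXiv:2302.00097.
14. D. Dauvergne, J. Ortmann, B. Virág, *The directed landscape*, Acta Math. 229 (2022).
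15. B. Efron, *Increasing properties of Pólya frequency functions*, Ann. Math. Statist. 36 (1965).
16. P. L. Ferrari, A. Occelli, *Time-time covariance for last passage percolation with generic initial profile*, Math. Phys. Anal. Geom. 22 (2019).
17. P. L. Ferrari, H. Spohn, *On time correlations for KPZ growth in one dimension*, SIGMA 12 (2016).
18. Y. Gu, J. Quastel, T. Xian, *Height function covariance and point-to-line coalescence in the directed landscape*, arXiv:2611.33444.
19. H. Kallabis, J. Krug, *Persistence of Kardar–Parisi–Zhang interfaces*, Europhys. Lett. 45 (1999).
20. G. F. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
21. G. Moreno Flores, J. Quastel, D. Remenik, *Endpoint distribution of directed polymers in 1+1 dimensions*, Comm. Math. Phys. 317 (2013).
22. V.-L. Nguyen, N. Zygouras, *Variants of geometric RSK, geometric PNG, and the multipoint distribution of the log-gamma polymer*, Int. Math. Res. Not. (2017).
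23. X. Shen, *Time correlations in the inverse-gamma polymer with flat initial condition*, arXiv:2408.07928.
24. X. Shen, *Independence property of the Busemann function in exactly solvable KPZ models*, arXiv:2308.11347.
25. K. A. Takeuchi, M. Sano, *Evidence for geometry-dependent universal fluctuations of the Kardar–Parisi–Zhang interfaces in liquid-crystal turbulence*, J. Stat. Phys. 147 (2012).
26. H. Tanaka, *Time reversal of random walks in one dimension*, Tokyo J. Math. 12 (1989).
27. X. Zhang, *Convergence from the log-gamma polymer to the directed landscape*, arXiv:2505.05685.
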